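\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\diam}{diam}

\title{Geodesics and cut loci of generic smooth metrics:\\ o-minimality and a $G_\delta$ theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
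\maketitle

\begin{abstract}
Let $M$ be a closed manifold of any dimension. We prove that, for a generic $C^\infty$ metric on $M$, the exponential map on bounded sets, the distance function and all Laplace eigenfunctions are definable in one polynomially bounded o-minimal structure. On an open dense set of metrics, the cut loci of all points are triangulable and have finitely many topological types, and the total cut locus is topologically stable. The same holds in any Baire class of metrics in which the analytic ones are dense, for example among metrics with prescribed analytic symmetries. These results follow from two general theorems. In any continuous family of smooth functions, the members generating a polynomially bounded o-minimal structure form a $G_\delta$ set. When this set is dense, each first-order property of a generic member is shared by all nearby members. No transversality assumption is made.
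\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Cut loci of a smooth metric}
\label{subsec: cut loci}

We start with the geometric problem, and turn to the general setting in Section~\ref{subsec: families}. Let $M$ be a closed connected manifold of positive dimension, realized as an analytic submanifold of some $\R^N$. Let $\cM$ be the space of smooth Riemannian metrics on $M$, with the $C^\infty$ topology. For $g\in\cM$, we write $d_g$ for the distance, $\Cut_g(p)$ for the cut locus of $p\in M$, and
\[
\Cut_g=\{(p,q)\in M\times M \mid q\in \Cut_g(p)\}
\]
for the total cut locus.

If $g$ is analytic, then $d_g$ is subanalytic~\cite{Tam} and every cut locus is triangulable~\cite{Buc1}. Smooth metrics can behave much worse: Gluck and Singer~\cite{GS} constructed a non-triangulable cut locus on every manifold of dimension at least $2$. This leads to the classical question of how much of the analytic picture survives for a generic smooth metric. For a base point fixed in advance, singularity theory gives generic triangulability and stability of the cut locus, see Buchner~\cite{Buc2} in dimension at most $6$ and Wall~\cite{Wal} in general. The exceptional set of metrics then depends on the point. The total cut locus, which governs geodesic motion planning~\cite{MS}, is not covered by these statements.

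O-minimality gives a strong form to the question. Recall that an expansion of the real field is \emph{o-minimal} if its definable subsets of $\R$ are finite unions of points and intervals. It is \emph{polynomially bounded} if each definable function $\R\to\R$ grows at most polynomially at $+\infty$. Sets definable in such a structure have the main finiteness properties of compact subanalytic sets~\cite{vdD}. Motivated by generic control systems, Grigoriev~\cite{Gri} showed that a generic smooth function on a cube generates an o-minimal structure; see Le Gal~\cite{LG} for a different approach. Their arguments use the freedom to perturb the jets of the function. They do not apply to flows, exponential maps or eigenfunctions, whose jets satisfy many relations. To our knowledge, it was open whether the distance function of a generic smooth metric is definable in any o-minimal structure.

Below, a set is \emph{residual} if it contains a countable intersection of dense open sets.

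\begin{thm}[O-minimality of generic metrics]
\label{thm: metrics}
For each $g$ in a residual subset of $\cM$, there is a polynomially bounded o-minimal expansion of the real field that defines the distance $d_g$, the set $\Cut_g$, every eigenfunction of the Laplacian of $g$, and the restriction of the exponential map to $\{(p,v)\in TM \mid |v|\leq R\}$ for every $R>0$.
\end{thm}

Topological conclusions hold on an open set. We call \emph{marked space} a triple $(X,Y,f)$, where $X$ is compact, $Y\subset X$ is closed and $f:X\to\R$ is continuous. It is \emph{equivalent} to $(X',Y',f')$ if there are a homeomorphism $h:X\to X'$ and an increasing homeomorphism $\tau$ of $\R$ such that $h(Y)=Y'$ and $f'\circ h=\tau\circ f$. A \emph{simplicial model} is a marked space $(|K|,|K'|,\ell)$, where $K'\subset K$ are subcomplexes of a standard simplex and $\ell$ is affine on each simplex, with integer values at the vertices. There are countably many simplicial models.

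\begin{thm}[Triangulation and stability of all cut loci]
\label{thm: cut loci}
Each metric in an open dense subset of $\cM$ has a neighborhood $U$, and finitely many simplicial models $\bK_0,\dots,\bK_s$, such that the following hold for every $g\in U$.
\begin{enumerate}
\item The marked space $(M\times M,\Cut_g,d_g)$ is equivalent to $\bK_0$.
\item For every $p\in M$, the marked space $(M,\Cut_g(p),d_g(p,\cdot))$ is equivalent to one of $\bK_1,\dots,\bK_s$. Each of these models occurs for some $p$.
\end{enumerate}
\end{thm}

The proofs never construct a perturbation of the metric, so the metric can be constrained.

\begin{thm}[Constrained metrics]
\label{thm: constrained}
Let $B$ be a metrizable Baire space and $u\mapsto g_u$ be a continuous map from $B$ to $\cM$. Assume that $g_u$ is analytic for a dense set of $u$. Then Theorems~\ref{thm: metrics} and~\ref{thm: cut loci} hold for the metrics $g_u$, with residual sets, open sets and neighborhoods taken in $B$.
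\end{thm}

\subsection{Tameness in families of smooth functions}
\label{subsec: families}

Let $B$ be a metrizable space. A \emph{family} over $B$ is a finite or countable collection of functions $F_i:B\times V_i\to\R$, where $V_i\subset\R^{n_i}$ is open and $u\mapsto F_i(u,\cdot)$ is continuous from $B$ to $C^\infty(V_i)$. The latter space carries the topology of locally uniform convergence of all derivatives.

A \emph{box} is a product of compact intervals of positive length with rational endpoints. Let $\cL$ be the language of ordered rings, with one more function symbol $F_{i,Q}$ for each $i$ and each box $Q\subset V_i$. For $u\in B$, let $\R_u$ be the real field in which $F_{i,Q}$ is interpreted as $F_i(u,\cdot)$ on $Q$ and as $0$ elsewhere. The word \emph{definable} allows real parameters, while \emph{$\cL$-formulas} and \emph{$\cL$-sentences} contain none.

\begin{dfn}[Tame parameters]
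We say that $u\in B$ is \emph{tame} if $\R_u$ is o-minimal and polynomially bounded.
\end{dfn}

For example, $u$ is tame if all the $F_i(u,\cdot)$ are analytic. O-minimality is a collection of finiteness statements, and finiteness statements do not usually pass from a dense set to a residual one. Our central result says that here they do.

\begin{thm}[Tameness is a $G_\delta$ property]
\label{thm: G delta}
In any family, the tame parameters form a $G_\delta$ subset of $B$.
\end{thm}

The next results require one hypothesis.

\begin{description}
\item[Density (Den).] The space $B$ is a Baire space and the tame parameters are dense in $B$.
\end{description}

\begin{thm}[First-order stability]
\label{thm: stability}
Under \emph{(Den)}, there is a residual set $B_*\subset B$ of tame parameters with the following property. If $u_0\in B_*$ and an $\cL$-sentence holds in $\R_{u_0}$, then it holds in $\R_u$ for every $u$ in a neighborhood of $u_0$. In particular, an $\cL$-sentence that holds for a dense set of parameters holds for an open dense set of parameters.
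\end{thm}

\subsection{Topological types and other corollaries}

Theorem~\ref{thm: cut loci} is an instance of the following statement.

\begin{cor}[Stability of topological types]
\label{cor: types}
Assume \emph{(Den)}. Suppose that fixed $\cL$-formulas define, in each $\R_u$, a set $P_u\subset\R^m$ and marked spaces $(X_{u,p},Y_{u,p},f_{u,p})_{p\in P_u}$ with $X_{u,p}\subset\R^n$. Then each point of an open dense subset of $B$ has a neighborhood $U$ and a finite list of simplicial models with the following property. For every $u\in U$, each of these marked spaces is equivalent to a model in the list, and each model in the list occurs.
\end{cor}

We give two more applications. The first extends Grigoriev's theorem from generic functions to the flows of generic vector fields.

\begin{cor}[Flows]
\label{cor: flows}
For a residual set of $m$-tuples of smooth vector fields on $M$, one polynomially bounded o-minimal structure defines the restrictions of their $m$ flows to $[-T,T]\times M$ for all $T>0$.
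\end{cor}

The second contrasts with the examples of~\cite{BLS}, in which an eigenfunction of a smooth metric has infinitely many isolated critical points.

\begin{cor}[Sums of eigenfunctions]
\label{cor: nodal}
In the setting of Theorem~\ref{thm: constrained}, let $\Lambda>0$. For each $u$ in an open dense subset of $B$, finitely many simplicial models represent all the marked spaces $(M,\varphi^{-1}(0),\varphi)$, where $\varphi$ is a linear combination of eigenfunctions of $g_u$ with eigenvalues at most $\Lambda$.
\end{cor}

\subsection{Discussion of the hypotheses and examples}
\label{subsec: discussion}

Analytic functions and tensor fields on $M$ are dense among smooth ones, by polynomial approximation in $\R^N$. Hence Theorem~\ref{thm: constrained} applies to $\cM$ itself. It also applies to the conformal class of an analytic metric, to the K\"ahler metrics $\omega_0+i\partial\bar\partial\varphi$ with $\omega_0$ analytic, and to the metrics induced by embeddings in a given Euclidean space. By averaging, it applies to the metrics invariant under an analytic action of a compact Lie group. In this last class, two points can be joined by a continuum of minimizing geodesics for all metrics. Thus degeneracies of infinite codimension are allowed.

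Polynomial boundedness cannot be dropped from Theorem~\ref{thm: G delta}. Let $B\subset C^\infty(\R)$ be the closed subspace of functions whose Taylor series at $0$ vanishes, and let $F(u,x)=u(x)$. Functions vanishing near $0$ are dense in $B$. Hence so are the products of $e^{-1/x^2}$ with polynomials, and these generate o-minimal structures~\cite{Wil}. On the other hand, taking both signs on $(0,1/k)$ is an open dense condition for each $k$. The o-minimal parameters therefore form a dense meager set, which is not a $G_\delta$.

In Theorem~\ref{thm: stability}, the neighborhood depends on the sentence, and the nearby structures need not be tame. Indeed, in $B=C^\infty(\R)$, sums of a polynomial and a non-zero bump function are dense, and Theorem~\ref{thm: Miller} shows that none of them is tame.

\subsection{Strategy of proof}

We close the family under composition, implicit functions and divided differences. Only rational constants are used, so the resulting class is countable. For a function in this class and a box, consider the alternative: the function is nowhere flat on the box, or it vanishes on the whole box. The first condition is open in $u$ and the second is closed. We show that these countably many alternatives characterize tameness.

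The first difficulty is to restore the real constants. At a suitable parameter $u_0$, we choose an analogue of a transcendence basis of $\R$. It gives every real number a deformation depending on $u$. We obtain a quasianalytic class at $u_0$, in which each germ has a deformation compatible with all operations.

The second difficulty is that the parameters near $u_0$ are not tame. We handle it by monomializing the deformed germs along an arbitrary sequence $u_k\to u_0$. This shows that universal sentences persist. Since the definable functions of a quasianalytic structure are piecewise given by terms, all sentences persist.

Several ingredients have earlier sources. The route to o-minimality through quasianalytic algebras is that of Rolin, Speissegger and Wilkie~\cite{RSW}; it is also followed in~\cite{RSS,LG}. Divided differences are used to deal with colliding points in~\cite{GY,Gri}. Eliminating parameters by non-singular equations is a technique of Wilkie~\cite{Wil}. Our monomialization adapts the algorithm of Bierstone and Milman~\cite[Sect.~4]{BM}, see also~\cite[Sect.~2]{RSW}. A recent preprint on the Hilbert--Arnold problem~\cite{HA} also combines Baire category with an o-minimal structure depending on a smooth family; we do not use its results.

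\subsection{Organization of the paper}

Section~\ref{sec: derived} recalls the theorems we need and introduces derived functions and rigid parameters. Section~\ref{sec: deformation} builds the quasianalytic class of a rigid parameter, together with its deformation. Monomialization is carried out in Section~\ref{sec: monomialization}. The general theorems are proved in Section~\ref{sec: general proofs}, and the geometric ones in Section~\ref{sec: geometry}.

\section{Derived functions and rigid parameters}
\label{sec: derived}

This section isolates the property of a parameter on which all later arguments rest, and shows that it is generic under (Den). A smooth function is \emph{flat} at a point if its Taylor series there, including the constant term, is zero. We allow functions of $0$ variables, and regard the point $\R^0$ as a box.

\subsection{Results from o-minimal geometry}

\begin{thm}[Miller~\cite{Mil}]
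\label{thm: Miller}
Let $f$ be a smooth function on an open subset of $\R^n$, definable in a polynomially bounded o-minimal expansion of the real field. If $f$ is flat at $a$, then it vanishes near $a$.
\end{thm}

A \emph{quasianalytic class} $\cC$ consists of a sheaf of $\R$-algebras of smooth functions on each $\R^n$, with the following properties. It contains the polynomials. It is closed under composition, partial derivatives, and the implicit function theorem. A germ at $0$ that vanishes on $\{x_i=0\}$ is divisible by $x_i$ in $\cC$. Finally, a flat germ is zero.

Let $\cL_\cC$ be the language of ordered rings with the following additional symbols: a constant for each real number; the reciprocal, with $0^{-1}=0$; the $m$-th roots, set to $0$ on negative numbers; and, for each $f$ of class $\cC$ near $[-1,1]^n$, the function equal to $f$ on this cube and to $0$ elsewhere. Let $\R_\cC$ be the corresponding structure on $\R$.

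\begin{thm}[Rolin--Speissegger--Wilkie, Rolin--Servi]
\label{thm: quasianalytic}
The structure $\R_\cC$ is o-minimal and polynomially bounded. For every definable $\eta:\R^n\to\R$, there are $\cL_\cC$-terms $t_1,\dots,t_r$ such that $\eta(x)\in\{t_1(x),\dots,t_r(x)\}$ for all $x$.
\end{thm}

The first assertion is proved in~\cite[Sect.~5]{RSW}. The second is~\cite[Cor.~5.3]{RS}, see also~\cite[Thm.~5.5]{Now}. We also use two standard facts. O-minimal expansions of fields have definable choice~\cite[Chap.~6]{vdD}, and o-minimality passes to elementary extensions~\cite{KPS}. The last result we need is the following.

\begin{thm}[Triangulation of functions, {\cite[Thm.~4.5]{Cos}}]
\label{thm: triangulation}
In an o-minimal expansion of a real closed field, let $X$ be a closed bounded definable set, $Y\subset X$ be definable, and $f$ be a continuous definable function on $X$. There are a finite simplicial complex $K$ and a definable homeomorphism $h:|K|\to X$ such that $h^{-1}(Y)$ is a union of open simplices and $f\circ h$ is affine on each simplex.
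\end{thm}

\subsection{Derived functions}

Fix a family $(F_i)$ over $B$. A \emph{parametric function} of $n$ variables is a function $H$ on an open set $D_H\subset B\times\R^n$ that is smooth in $x\in\R^n$, and whose $x$-derivatives of all orders, including order $0$, are continuous on $D_H$. We consider three operations.

\begin{description}
\item[Composition.] Given $H$ of $m$ variables and $G_1,\dots,G_m$ of $n$ variables, form the function $H(u,G_1(u,x),\dots,G_m(u,x))$ on its natural domain. For $m=0$, this adds dummy variables.

\item[Divided difference.] Given $H(u,x,t)$ with $t\in\R$, form
\[
\delta H(u,x,s,t)=\int_0^1\partial_tH\big(u,x,s+\theta(t-s)\big)\,d\theta
\]
wherever the segment of integration lies in $D_H$. It satisfies
\begin{equation}
\label{eq: divided difference}
H(u,x,t)-H(u,x,s)=(t-s)\,\delta H(u,x,s,t),\qquad \delta H(u,x,t,t)=\partial_tH(u,x,t).
\end{equation}

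\item[Simple root.] Given $H(u,x,t)$ and rationals $p<q$, consider those $(u,x)$ for which $\{(u,x)\}\times[p,q]\subset D_H$, $\partial_tH>0$ on this segment, and $H(u,x,p)<0<H(u,x,q)$. On this set, form the function giving the unique zero of $H(u,x,\cdot)$ in $(p,q)$.
\end{description}

Each operation produces a parametric function. The domains are open by compactness of the segments. A simple root is continuous by monotonicity, and its derivatives are given by the implicit function formulas.

\begin{dfn}[Derived functions]
A \emph{derived function} is one obtained by finitely many of these operations from the $F_i$ and the polynomials with rational coefficients.
\end{dfn}

There are countably many derived functions. They are closed under sums, products and permutations of variables, hence under all partial derivatives by~\eqref{eq: divided difference}.

\begin{lem}[Flat points at a tame parameter]
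\label{lem: tame flat}
Let $u$ be tame, $H$ be derived, and $Q$ be a box with $\{u\}\times Q\subset D_H$. If $H(u,\cdot)$ is flat at a point of $Q$, then it vanishes on $Q$.
\end{lem}

\begin{proof}
Each $F_i(u,\cdot)$ is definable in $\R_u$ near every point of its domain. The three operations preserve this property; for divided differences, use~\eqref{eq: divided difference}. So $H(u,\cdot)$ is locally definable, and its flat points form an open set by Theorem~\ref{thm: Miller}. This set is also relatively closed, and $Q$ is connected.
\end{proof}

\subsection{Rigid parameters}

Given a derived function $H$ of $n$ variables and a box $Q\subset\R^n$, let
\begin{align*}
D(H,Q)&=\{u\in B \mid \{u\}\times Q\subset D_H\},\\
Z(H,Q)&=\{u\in D(H,Q) \mid H(u,\cdot)\text{ is flat at some point of }Q\},\\
N(H,Q)&=\{u\in D(H,Q) \mid H(u,\cdot)=0\text{ on }Q\}.
\end{align*}
The set $D(H,Q)$ is open. The other two are closed in it, by compactness of $Q$ and continuity of the derivatives of $H$. Lemma~\ref{lem: tame flat} says that $Z(H,Q)\setminus N(H,Q)$ contains no tame parameter.

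\begin{dfn}[Rigidity]
A parameter $u_0\in B$ is \emph{rigid} if the following holds for every derived $H$ and every $a$ with $(u_0,a)\in D_H$: if $H(u_0,\cdot)$ is flat at $a$, then $H$ vanishes on a neighborhood of $(u_0,a)$ in $B\times\R^n$.
\end{dfn}

\begin{prop}[Rigidity is generic]
\label{prop: rigid generic}
Under \emph{(Den)}, the rigid parameters form a residual set.
\end{prop}

\begin{proof}
The countably many sets $Z(H,Q)$ are locally closed, so their boundaries are nowhere dense. Let $u_0$ lie on none of these boundaries, and suppose that $H(u_0,\cdot)$ is flat at $a$. Choose a box $Q$ that contains $a$ in its interior and satisfies $u_0\in D(H,Q)$. Then $u_0$ belongs to $Z(H,Q)$, hence to its interior $U$. The set $U\setminus N(H,Q)$ is open and contains no tame parameter, so it is empty. Thus $H=0$ on $U\times Q$.
\end{proof}

\section{The quasianalytic class of a rigid parameter}
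\label{sec: deformation}

In this section and the next, $u_0$ is a fixed rigid parameter, and (Den) is not assumed. We first reintroduce real constants. Then we construct rings of germs on $B\times\R^n$ whose elements are determined by their Taylor series at $u_0$.

\subsection{Real constants}

\begin{dfn}[Free tuples]
A tuple $b\in\R^m$ is \emph{free} if, for every derived $H$ that is defined and vanishes at $(u_0,b)$, the function $H(u_0,\cdot)$ is flat at $b$.
\end{dfn}

The empty tuple is free. Permutations and subtuples of a free tuple are free.

\begin{lem}[Quasianalyticity of slices]
\label{lem: slices}
Let $H(u,y,x)$ be derived and defined at $(u_0,c,a)$, where $c\in\R^m$. If $H(u_0,c,\cdot)$ is flat at $a$, then it vanishes near $a$.
\end{lem}

\begin{proof}
Replacing $H$ by $H(u,y,z+x)$ and $c$ by $(c,a)$, we may assume that $a=0$. We treat this case by induction on $m$.

Suppose that $c$ is free, which includes the case $m=0$. Each derived function $\partial_x^\alpha H(u,y,0)$ vanishes at $(u_0,c)$, so it is flat in $y$ there. Hence $H(u_0,\cdot,\cdot)$ is flat at $(c,0)$, and rigidity concludes.

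Suppose that $c$ is not free. Then some derived function, taken at $u_0$, has a finite positive order of vanishing at $c$. One of its derivatives $G$ vanishes at $(u_0,c)$ and has a non-zero first derivative there. After permuting variables and changing sign, we have $\partial_{y_m}G(u_0,c)>0$. Write $c=(c',c_m)$. The simple root operation, on a small rational interval around $c_m$, gives a derived $\varphi$ with $\varphi(u_0,c')=c_m$. The induction hypothesis applies to $H(u,y',\varphi(u,y'),x)$ and $c'$.
\end{proof}

\begin{lem}[Slices at a free tuple]
\label{lem: free slices}
Let $b$ be free, and let $H(u,y,x)$ be derived and defined at $(u_0,b,a)$. If $H(u_0,b,\cdot)$ is flat at $a$, then $H$ vanishes on a full neighborhood of $(u_0,b,a)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem: slices}, the function $H(u_0,b,\cdot)$ vanishes on an open neighborhood $W$ of $a$. Let $q\in W$ have rational coordinates. For each $\alpha$, the function $(u,y)\mapsto\partial_x^\alpha H(u,y,q)$ is derived and vanishes at $(u_0,b)$. Since $b$ is free, it follows that $H(u_0,\cdot,\cdot)$ is flat at $(b,q)$. Letting $q\to a$, we see that it is flat at $(b,a)$. Rigidity concludes.
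\end{proof}

By Zorn's Lemma, there is a maximal set $\fb\subset\R$ such that every tuple of distinct elements of $\fb$ is free. We fix one. A \emph{$\fb$-tuple} is a finite, possibly empty, tuple of distinct elements of $\fb$.

\begin{lem}[The set $\fb$ generates $\R$]
\label{lem: basis}
For every $c\in\R$, there are a $\fb$-tuple $b$ and a derived $\varphi$ such that $\varphi(u_0,b)=c$.
\end{lem}

\begin{proof}
This is clear if $c\in\fb$. Otherwise, by maximality, $(b,c)$ is not free for some $\fb$-tuple $b$. So some derived $H$ vanishes at $(u_0,b,c)$, while $H(u_0,\cdot,\cdot)$ is not flat at $(b,c)$. By Lemma~\ref{lem: free slices}, the function $t\mapsto H(u_0,b,t)$ is not flat at $c$. One of the functions $\pm\partial_t^jH$ therefore vanishes at $(u_0,b,c)$ with positive $t$-derivative. We take its simple root.
\end{proof}

\subsection{Deformed germs}

\begin{dfn}[Rings of deformed germs]
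For $a\in\R^n$, let $\cO(a)$ be the set of germs at $(u_0,a)\in B\times\R^n$ of the functions $(u,x)\mapsto H(u,b,x)$, where $b$ is a $\fb$-tuple and $H$ is a derived function defined at $(u_0,b,a)$. The \emph{Taylor series} of such a germ is that of $H(u_0,b,\cdot)$ at $a$. We write $\cO_n$ for $\cO(0)$, with $0\in\R^n$.
\end{dfn}

Finitely many germs can always be written with the same $\fb$-tuple. So the $\cO(a)$ are rings, and they are closed under partial derivatives, composition and the implicit function theorem in $x$. They contain the coordinates and the germs of the $F_i$.

\begin{prop}[Properties of deformed germs]
\label{prop: germs}
The following hold.
\begin{enumerate}
\item \label{item: injective} An element of $\cO(a)$ with zero Taylor series is zero.
\item \label{item: constants} For each $c\in\R$, there is a unique $c^\sharp\in\cO_0$ such that $c^\sharp(u_0)=c$. It is constant if $c\in\Q$.
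\item \label{item: division} If the Taylor series of $H\in\cO_n$ is divisible by $x_i$, then $H$ is divisible by $x_i$ in $\cO_n$.
\end{enumerate}
\end{prop}

\begin{proof}
Item~\ref{item: injective} follows from Lemma~\ref{lem: free slices}. Item~\ref{item: constants} follows from it and Lemma~\ref{lem: basis}. In Item~\ref{item: division}, the restriction of $H$ to $\{x_i=0\}$ has zero Taylor series, so it is zero. The quotient is then a divided difference, by~\eqref{eq: divided difference} with $s=0$.
\end{proof}

We say that a smooth function $f$ on an open set $V\subset\R^n$ is of class $\cC$ if, for every $a\in V$, its germ at $a$ is obtained by setting $u=u_0$ in an element of $\cO(a)$. This element is unique by Proposition~\ref{prop: germs}.\ref{item: injective}. We call it the \emph{deformation} of $f$ at $a$. The closure properties above and Proposition~\ref{prop: germs} show that $\cC$ is a quasianalytic class, which contains every $F_i(u_0,\cdot)$. Theorem~\ref{thm: quasianalytic} then gives the following.

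\begin{cor}[Rigid parameters are tame]
\label{cor: rigid tame}
Every set definable in $\R_{u_0}$ is definable in $\R_\cC$. In particular, $u_0$ is tame.
\end{cor}

We will also need to deform functions on a whole cube.

\begin{lem}[Gluing]
\label{lem: gluing}
Let $f$ be of class $\cC$ near $[-1,1]^n$. There is a parametric function $f^\sharp$, defined near $\{u_0\}\times[-1,1]^n$, whose germ at each point $(u_0,a)$ of this set is the deformation of $f$ at $a$.
\end{lem}

\begin{proof}
Cover the cube by finitely many open balls $W_j$ such that $f=H_j(u_0,b_j,\cdot)$ near $\overline{W_j}$, with $H_j$ derived and $b_j$ a $\fb$-tuple. By uniqueness of deformations, $H_j(u,b_j,x)$ and $H_l(u,b_l,x)$ agree near every point of $\{u_0\}\times(\overline{W_j}\cap\overline{W_l})$. By compactness, there is an open neighborhood $U$ of $u_0$ such that each $H_j(u,b_j,x)$ is defined on $U\times W_j$, and any two of them agree on the overlap. They glue to give $f^\sharp$.
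\end{proof}

\section{Monomialization along a sequence}
\label{sec: monomialization}

We now show that a sign condition which is satisfiable at parameters tending to $u_0$ is satisfiable at $u_0$. For a monomial this is immediate, so we reduce to that case.

\subsection{Lifts and normal germs}

A germ $U\in\cO_n$ is a \emph{unit} if $U(u_0,0)\neq0$. A germ is \emph{normal} if it equals $x^\alpha U$ for some $\alpha\in\N^n$ and some unit $U$.

\begin{lem}[Normal germs]
\label{lem: normal}
Every factor in $\cO_n$ of a normal germ is normal. If $x^\alpha U$ and $x^\beta V$ are normal, and their difference is normal or zero, then $\alpha\leq\beta$ or $\beta\leq\alpha$ componentwise.
\end{lem}

\begin{proof}
The first claim holds for formal power series. It follows in $\cO_n$ by Proposition~\ref{prop: germs}.\ref{item: division}.

Suppose that $\alpha$ and $\beta$ are incomparable. Then $x^\alpha$ and $x^\beta$ both occur in the Taylor series of the difference. The difference is therefore normal, with an exponent $\gamma$ such that $\gamma\leq\alpha$ and $\gamma\leq\beta$. Since $x^\gamma$ occurs in it, we also have $\gamma\geq\alpha$ or $\gamma\geq\beta$. This is a contradiction.
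\end{proof}

\begin{dfn}[Lifts]
Let $(u_k,x^{(k)})\to(u_0,0)$ in $B\times\R^n$. A \emph{lift} for this sequence consists of a map germ $\rho\in(\cO_n)^n$ with $\rho(u_0,0)=0$, and of points $y^{(k)}\to0$ such that $x^{(k)}=\rho(u_k,y^{(k)})$ along a subsequence. It \emph{makes $H$ normal} if $H(u,\rho(u,y))$ is normal.
\end{dfn}

A lift can be composed with a lift for the new sequence $(u_k,y^{(k)})$. Lifts send units to units.

\begin{prop}[Monomialization]
\label{prop: monomialization}
For every non-zero $H\in\cO_n$ and every sequence tending to $(u_0,0)$, some lift makes $H$ normal.
\end{prop}

\begin{proof}
We use induction on $n$. If $n=0$, then $H$ is a unit by Proposition~\ref{prop: germs}.\ref{item: injective}. Let $n\geq1$ and write $x=(x',t)$. We call \emph{order} of $H$ the order of vanishing of $t\mapsto H(u_0,0,t)$ at $0$. The Taylor series of $H$ is non-zero, so the order is finite after an invertible rational linear change of variables. We prove the following by induction on $d$.
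\begin{quote}
$(P_d)$ For every germ $H$ of order at most $d$ and every sequence tending to $(u_0,0)$, some lift makes $H,x_1,\dots,x_{n-1}$ all normal.
\end{quote}
The identity proves $(P_0)$. Assume $(P_{d-1})$, and let $H$ have order $d\geq1$.

\paragraph{Step 1: Preparation.}
The equation $\partial_t^{d-1}H=0$ has a solution $t=\varphi(u,x')$ with $\varphi\in\cO_{n-1}$ and $\varphi(u_0,0)=0$. Substituting $t+\varphi(u,x')$ for $t$ is a lift that preserves $x'$ and the order. So we may assume that $\partial_t^{d-1}H(u,x',0)=0$. Repeated division by $t$ gives
\[
H=t^dU+\sum_{j=2}^d c_j(u,x')\,t^{d-j},
\]
where $U$ is a unit, $c_j\in\cO_{n-1}$ and $c_j(u_0,0)=0$. Let $J=\{j \mid c_j\neq0\}$. If $J$ is empty, we are done.

Otherwise, form the product of $x_1,\dots,x_{n-1}$, of the $c_j$ with $j\in J$, and of the non-zero differences $c_j^{d!/j}-c_l^{d!/l}$ with $j,l\in J$. By the induction on $n$, a lift in the variables $x'$ makes this product normal. By Lemma~\ref{lem: normal}, all its factors become normal. If $c_j$ acquires the exponent $\beta_j$, then the multi-indices $\alpha_j=(d!/j)\beta_j$ are non-zero and totally ordered.

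Next, substitute $\pm z_i^{d!}$ for the $i$-th new variable, for each $i<n$. This is a lift, once we pass to a subsequence along which the signs of the coordinates are constant. Calling the variables $x'$ again, we obtain
\begin{equation}
\label{eq: prepared}
H=t^dU+\sum_{j\in J}(x')^{j\alpha_j}\,t^{d-j}\,U_j,
\end{equation}
where $U$ and the $U_j$ are units of $\cO_n$, $\emptyset\neq J\subset\{2,\dots,d\}$, and the $\alpha_j\in\N^{n-1}\setminus\{0\}$ are totally ordered.

The former coordinates $x_1,\dots,x_{n-1}$ are now monomials in $x'$ times units. It thus suffices to prove the conclusion of $(P_d)$ for germs of the form~\eqref{eq: prepared}. We do so by induction on $|\alpha|$, where $\alpha=\min_j\alpha_j$.

\paragraph{Step 2: Blowing up.}
Choose $i<n$ such that $\alpha\geq e_i$, where $e_i$ is the $i$-th basis vector. Along a subsequence, one of two cases occurs.

In the first case, $x_i^{(k)}=t^{(k)}w^{(k)}$ with $w^{(k)}\to0$. This includes the case where $x_i^{(k)}=0$ infinitely often. We substitute $x_i=tw$. Each term of the sum in~\eqref{eq: prepared} becomes divisible by $t^dw$, so $H$ becomes $t^d$ times a unit. The coordinates $x_1,\dots,x_{n-1}$ become monomials, and we are done.

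In the second case, $t^{(k)}/x_i^{(k)}\to\lambda\in\R$. We substitute $t=x_i(\lambda^\sharp(u)+s)$, which is a lift because $\lambda^\sharp(u_k)\to\lambda$. Then $H$ becomes $x_i^dH_1$, where
\[
H_1=(\lambda^\sharp+s)^d\,U+\sum_{j\in J}(x')^{j(\alpha_j-e_i)}(\lambda^\sharp+s)^{d-j}\,U_j
\]
and the units are composed with the substitution. Since $t=0$ when $x'=0$, we have $H_1(u_0,0,s)=P(\lambda+s)$, where
\[
P(w)=U(u_0,0)\,w^d+\sum_{j\in J,\ \alpha_j=e_i}U_j(u_0,0)\,w^{d-j}.
\]

If $\lambda$ is not a root of $P$ of multiplicity $d$, then $H_1$ has order less than $d$ and $(P_{d-1})$ applies. If it is, then $\lambda=0$, because $P$ has no term of degree $d-1$. Hence $P$ is a multiple of $w^d$, and no $\alpha_j$ equals $e_i$. In particular, this cannot happen when $|\alpha|=1$. As $\lambda^\sharp=0$, the germ $H_1$ then has the form~\eqref{eq: prepared} with $\alpha-e_i$ in place of $\alpha$, and the induction on $|\alpha|$ applies.

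Either way, some lift makes $H_1,x_1,\dots,x_{n-1}$ normal. It also makes $x_i^dH_1$ normal.
\end{proof}

\subsection{Specialization of signs}

\begin{cor}[Specialization of signs]
\label{cor: signs}
Let $H_1,\dots,H_r\in\cO(a)$ and $(u_k,x^{(k)})\to(u_0,a)$. Suppose that $H_j(u_k,x^{(k)})$ has sign $\sigma_j\in\{-1,0,1\}$ for all $j$ and $k$. Then there are points $x$ arbitrarily close to $a$ such that $H_j(u_0,x)$ has sign $\sigma_j$ for all $j$.
\end{cor}

\begin{proof}
Translating by $a^\sharp(u)=(a_i^\sharp(u))_i$, we may assume that $a=0$. We may also discard the zero germs. Apply Proposition~\ref{prop: monomialization} to the product of the others. By Lemma~\ref{lem: normal}, we have $H_j(u,\rho(u,y))=y^{\beta_j}U_j(u,y)$ on a neighborhood of $(u_0,0)$, on which each $U_j$ has constant non-zero sign. The signs of these functions do not depend on $u$. So the points $x=\rho(u_0,y^{(k)})$, for large $k$, have the required property.
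\end{proof}

\section{Proofs of the general theorems}
\label{sec: general proofs}

We first deduce the $G_\delta$ theorem from Section~\ref{sec: deformation}. We then pass from sign conditions to arbitrary sentences, and from sentences to topological types.

\subsection{Proof of Theorem~\ref{thm: G delta}: tameness is a \texorpdfstring{$G_\delta$}{G-delta} property}

\begin{proof}[Proof of Theorem~\ref{thm: G delta}]
Let $E$ be the union of the countably many sets $Z(H,Q)\setminus N(H,Q)$. Each of them is locally closed in the metrizable space $B$, so $E$ is an $F_\sigma$ set. By Lemma~\ref{lem: tame flat}, it contains no tame parameter.

Conversely, let $u\notin E$, and restrict the family to the one-point space $\{u\}$. The three operations commute with this restriction. So the derived functions of the restricted family are the functions $H(u,\cdot)$ with $H$ derived. Since $u\notin E$, each of them vanishes near each of its flat points. This means that $u$ is rigid for the restricted family. By Corollary~\ref{cor: rigid tame}, it is tame.
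\end{proof}

\subsection{Proof of Theorem~\ref{thm: stability}: first-order stability}

Let $u_0$ be rigid, and let $\cC$ be the class of Section~\ref{sec: deformation}. Fix representatives of the germs $c^\sharp$, and functions $f^\sharp$ given by Lemma~\ref{lem: gluing}. For any finite part of $\cL_\cC$ and all $u$ close enough to $u_0$, we define a structure $\R_u^\sharp$ on $\R$ as follows. The constant $c$ is interpreted as $c^\sharp(u)$. The symbol of $f$ is interpreted as $f^\sharp(u,\cdot)$ on the cube and as $0$ elsewhere. The ring operations, order, reciprocal and roots keep their meaning. For $u=u_0$, these are the interpretations of $\R_\cC$.

\begin{lem}[Persistence of universal sentences]
\label{lem: universal}
A universal $\cL_\cC$-sentence that holds in $\R_\cC$ holds in $\R^\sharp_u$ for all $u$ near $u_0$.
\end{lem}

\begin{proof}
Let $\theta(x)$ be quantifier-free. Suppose that $u_k\to u_0$ and that $\theta(x^{(k)})$ holds in $\R^\sharp_{u_k}$. Since $B$ is metrizable, it suffices to show that $\theta$ is satisfiable in $\R_\cC$.

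We introduce a variable for each subterm, and express reciprocals and roots by polynomial conditions. This preserves satisfiability in each $\R_u^\sharp$. So we may assume that $\theta$ is a Boolean combination of atoms of two kinds. The first are sign conditions on polynomials with integer coefficients in the variables and constant symbols. The second are equations $x_l=f(x_{i_1},\dots,x_{i_m})$.

Along a subsequence, each coordinate of $x^{(k)}$ converges in $[-\infty,+\infty]$. Let $I$ be the set of indices for which the limit is infinite. Set $z_j=1/x_j$ for $j\in I$, and $z_j=x_j$ otherwise. Then $z^{(k)}$ converges to a finite point $a$. Consider the pairs $(u,z)$ near $(u_0,a)$ with $z_j\neq0$ for all $j\in I$. For such pairs, the truth of each atom is determined by the signs of finitely many elements of $\cO(a)$, as follows.
\begin{itemize}
\item For a polynomial atom, multiply the polynomial by a large even power of $\prod_{j\in I}z_j$.
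\item For an atom $x_l=f(x_{i_1},\dots,x_{i_m})$, suppose first that the limit of the tuple of arguments is not in $[-1,1]^m$. Then the atom reads $x_l=0$ for $z$ near $a$, and we are in the previous case.
\item If this limit is in $[-1,1]^m$, then no $i_j$ belongs to $I$. The atom is decided by the signs of $1-z_{i_j}^2$ for $1\leq j\leq m$, of $x_l$, and of $x_l-f^\sharp(u,z_{i_1},\dots,z_{i_m})$. If $l\in I$, we multiply the last two functions by $z_l^2$.
\end{itemize}
Add the coordinates $z_j$, $j\in I$, to this list of germs. Along a subsequence, all signs at $(u_k,z^{(k)})$ are constant. Corollary~\ref{cor: signs} gives a point $z$ near $a$ with the same signs at $u_0$. It has $z_j\neq0$ for $j\in I$, and the corresponding point $x$ satisfies $\theta$ in $\R_\cC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: stability}]
Let $B_*$ be the set of rigid parameters. It is residual by Proposition~\ref{prop: rigid generic}, and its elements are tame by Corollary~\ref{cor: rigid tame}. Fix $u_0\in B_*$.

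\paragraph{Step 1: Eliminating quantifiers near $u_0$.}
We claim that, for every $\cL_\cC$-formula, there is one quantifier-free formula equivalent to it in $\R_u^\sharp$ for all $u$ in a neighborhood of $u_0$. By induction on formulas, it suffices to consider $\exists y\,\psi(x,y)$, with $\psi$ quantifier-free and $y$ a single variable.

By definable choice and Theorem~\ref{thm: quasianalytic}, there are terms $t_1,\dots,t_r$ such that $\R_\cC$ satisfies
\[
\forall x\,\forall y\ \Big(\psi(x,y)\implies\bigvee_{j=1}^r\psi\big(x,t_j(x)\big)\Big).
\]
If the tuple $x$ is empty, one constant symbol suffices. This sentence is universal, so it holds in $\R_u^\sharp$ for $u$ near $u_0$, by Lemma~\ref{lem: universal}. For these $u$, the formula $\exists y\,\psi(x,y)$ is equivalent to $\bigvee_j\psi(x,t_j(x))$. This proves the claim.

A quantifier-free sentence is universal. Hence, by the claim and Lemma~\ref{lem: universal}, every $\cL_\cC$-sentence that holds in $\R_\cC$ holds in $\R_u^\sharp$ for $u$ near $u_0$.

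\paragraph{Step 2: Returning to the language $\cL$.}
Given a symbol $F_{i,Q}$, let $A$ be a rational affine bijection from $Q$ onto the cube, and let $f=F_i(u_0,A^{-1}\cdot)$. By uniqueness of deformations and compactness, $f^\sharp(u,\cdot)=F_i(u,A^{-1}\cdot)$ on the cube for $u$ near $u_0$. Rational constants are not deformed. So the term $f(Ax)$ has in $\R_u^\sharp$ the interpretation that $F_{i,Q}(x)$ has in $\R_u$. Step~1 therefore applies to every $\cL$-sentence.

Finally, suppose that a sentence holds for a dense set of parameters. Its negation cannot hold at a point of $B_*$, since it would then hold on an open set. So the sentence holds on a neighborhood of the dense set $B_*$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor: types}: topological types}

\begin{proof}[Proof of Corollary~\ref{cor: types}]
Let $\bK=(|K|,|K'|,\ell)$ be a simplicial model, $\theta(c,z,x)$ be an $\cL$-formula, and $r\in\N$. There is an $\cL$-formula $\chi_{\bK,\theta,r}(p)$ which expresses the following in every $\R_u$.
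\begin{quote}
There exist a tuple $c$ and numbers $t_0<\dots<t_r$ such that $\theta(c,\cdot,\cdot)$ defines the graph of a homeomorphism $h:|K|\to X_{u,p}$, with $h(|K'|)=Y_{u,p}$ and $\tau\circ f_{u,p}\circ h=\ell$.
\end{quote}
Here $\tau$ is the continuous function that sends $t_i$ to $i$, is affine on each $[t_i,t_{i+1}]$, and has slope $1$ outside $[t_0,t_r]$. If this formula holds, then the marked space is equivalent to $\bK$, whether or not $u$ is tame.

Let $u_0\in B_*$. We claim that, in any elementary extension of $\R_{u_0}$, each point $p$ satisfying the formula for $P_{u_0}$ satisfies some $\chi_{\bK,\theta,r}$. The extension is o-minimal, so Theorem~\ref{thm: triangulation} applies to the triple $(X,Y,f)$ defined by $p$. The preimage of $Y$ is closed, hence it is a subcomplex. Let $t_0<\dots<t_r$ be the values of $f\circ h$ at the vertices. Cut the simplices along the corresponding level sets, and triangulate the resulting polyhedral complex without adding vertices. Each new simplex is mapped by $f\circ h$ into an interval on which $\tau$ is affine, and each vertex is mapped to some $t_i$. So $\tau\circ f\circ h$ is affine on each simplex, with integer values at the vertices. Identifying the complex with a subcomplex of a standard simplex proves the claim.

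By the compactness theorem of first-order logic, finitely many formulas $\chi_1,\dots,\chi_s$ of this kind cover $P_{u_0}$. We discard those that no point of $P_{u_0}$ satisfies. Then $\R_{u_0}$ satisfies the $\cL$-sentence
\[
\Big(\forall p\in P\ \bigvee_{j=1}^s\chi_j(p)\Big)\ \wedge\ \bigwedge_{j=1}^s\big(\exists p\in P\ \chi_j(p)\big).
\]
By Theorem~\ref{thm: stability}, it holds on an open neighborhood of $u_0$. The union of these neighborhoods over $u_0\in B_*$ is the required open dense set.
\end{proof}

\section{Proofs of the geometric results}
\label{sec: geometry}

It remains to encode the geometric objects as families. Since analytic metrics are dense in $\cM$, Theorems~\ref{thm: metrics} and~\ref{thm: cut loci} are the case $B=\cM$ of Theorem~\ref{thm: constrained}.

Let $V\subset\R^N$ be a tubular neighborhood of $M$ on which the nearest point projection $\pi:V\to M$ is analytic. For $x\in V$, let $P_x$ be the orthogonal projection onto $T_{\pi(x)}M$. It depends analytically on $x$.

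\subsection{Proof of Theorem~\ref{thm: constrained}: generic metrics}

\begin{proof}[Proof of Theorem~\ref{thm: constrained}]
We treat the distance first, and then add the eigenfunctions.

\paragraph{Step 1: The family.}
Consider the family formed by the components of $\pi$, of $x\mapsto P_x$, and of the following maps on $B\times V\times\R^N$:
\[
E(u,x,v)=\exp^{g_u}_{\pi(x)}(P_xv),\qquad G(u,x,v)=(g_u)_{\pi(x)}(P_xv,P_xv).
\]
Geodesics on $M$ are complete. By the standard theory of ordinary differential equations, these maps are smooth in $(x,v)$, and depend continuously on $u$ with all their derivatives. They are analytic when $g_u$ is analytic. Hence (Den) holds.

The manifold $M$ is covered by finitely many boxes contained in $V$, and in their union it is given by $\pi(x)=x$. So $M$ is defined by an $\cL$-formula that does not depend on $u$. For each positive integer $R$, the same is true of
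\[
T_R=\{(x,v) \mid x\in M,\ P_xv=v,\ |v|\leq R\},
\]
and of the restrictions of $E$ and $G$ to $T_R$.

\paragraph{Step 2: Distance and cut loci.}
Let $B_R$ be the set of $u$ such that
\[
\diam(M,g_u)^2<R^2\min\{G(u,x,v) \mid (x,v)\in TM,\ |v|=1\}.
\]
These sets are open and cover $B$. If $u\in B_R$, then every minimizing geodesic parametrized by $[0,1]$ has its initial data in $T_R$. Hence
\begin{equation}
\label{eq: distance}
d_{g_u}(x,y)^2=\min\{G(u,x,v) \mid (x,v)\in T_R,\ E(u,x,v)=y\}.
\end{equation}
A point $y$ lies outside $\Cut_{g_u}(x)$ exactly when a minimizing geodesic from $x$ to $y$ extends as a minimizing geodesic beyond $y$. Therefore
\begin{equation}
\label{eq: cut}
y\in\Cut_{g_u}(x)\iff\forall z\in M\setminus\{y\},\quad d_{g_u}(x,z)<d_{g_u}(x,y)+d_{g_u}(y,z).
\end{equation}

On $B_R$, the distance and the total cut locus are thus defined by fixed $\cL$-formulas. The total cut locus is closed, by continuity of the cut time on the unit tangent bundle. We apply Corollary~\ref{cor: types} over $B_R$ twice: to the single marked space $(M\times M,\Cut_{g_u},d_{g_u})$, and to the marked spaces $(M,\Cut_{g_u}(p),d_{g_u}(p,\cdot))$ indexed by $p\in M$. Intersecting the two open dense sets, and then taking the union over $R$, gives the conclusion of Theorem~\ref{thm: cut loci}.

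\paragraph{Step 3: Spectral projectors.}
For $\lambda\in\Q$, let $O_\lambda$ be the set of $u$ such that $\lambda$ is not an eigenvalue of the Laplacian of $g_u$. The eigenvalues depend continuously on the metric. So $O_\lambda$ is open, and the number of eigenvalues below $\lambda$, counted with multiplicity, is locally constant on it. For $u\in O_\lambda$ and $x,y\in V$, let
\[
\Pi_\lambda(u,x,y)=\sum_j\varphi_j(\pi(x))\,\varphi_j(\pi(y)),
\]
where $(\varphi_j)$ is an orthonormal eigenbasis for the eigenvalues below $\lambda$. This kernel does not depend on the basis. By analytic elliptic regularity, it is analytic when $g_u$ is analytic.

If $u_k\to u$ in $O_\lambda$, then elliptic estimates bound the bases for $u_k$ in every $C^r$ norm. Any subsequence of these bases therefore has a further subsequence converging in $C^\infty$ to such a basis for $u$. Thus $u\mapsto\Pi_\lambda(u,\cdot,\cdot)$ is continuous from $O_\lambda$ to $C^\infty(V\times V)$.

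\paragraph{Step 4: One structure for all the objects.}
Set $\Pi_\lambda=0$ for $u\notin O_\lambda$. For a finite set $S\subset\Q$, let $B^S=B\setminus\bigcup_{\lambda\in S}\partial O_\lambda$, which is open and dense. The functions of Step~1 together with $(\Pi_\lambda)_{\lambda\in S}$ form a family over $B^S$ whose tame parameters are dense. By Theorem~\ref{thm: G delta}, they form a residual subset of $B$.

Let $u$ belong to all of these countably many residual sets. Consider the structure generated by the restrictions to boxes of the functions of Step~1 and of all the $\Pi_\lambda(u,\cdot,\cdot)$. Each formula involves finitely many symbols, so this structure is o-minimal and polynomially bounded. It defines the exponential map on every $T_R$. It defines $d_{g_u}$ and $\Cut_{g_u}$ by~\eqref{eq: distance} and~\eqref{eq: cut}. Finally, any eigenfunction is a finite linear combination of functions $\Pi_\lambda(u,\cdot,y)$ with $y\in M$, where $\lambda$ is a rational number above its eigenvalue and outside the spectrum. This gives the conclusion of Theorem~\ref{thm: metrics}.
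\end{proof}

\subsection{Flows and sums of eigenfunctions}

\begin{proof}[Proof of Corollary~\ref{cor: flows}]
Let $B$ be the Fr\'echet space of $m$-tuples of smooth vector fields, and let $\Phi^t_{u,j}$ be the flow of the $j$-th field of $u$. The components of the maps $(u,t,x)\mapsto\Phi^t_{u,j}(\pi(x))$ on $B\times\R\times V$ form a family. Analytic tuples are dense and their flows are analytic. So the tame parameters form a dense $G_\delta$, by Theorem~\ref{thm: G delta}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: nodal}]
For rational $\lambda>\Lambda$ and $r\geq1$, let $O_{\lambda,r}\subset O_\lambda$ be the set where exactly $r$ eigenvalues, counted with multiplicity, lie below $\lambda$. These sets are open and cover $B$. Over each of them, the components of $\pi$ and the kernel $\Pi_\lambda$ form a family satisfying (Den). The sum of the eigenspaces below $\lambda$ consists exactly of the functions
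\[
\varphi=\sum_{j=1}^rc_j\,\Pi_\lambda(u,\cdot,y_j),\qquad (c,y)\in\R^r\times M^r.
\]
We apply Corollary~\ref{cor: types} to the marked spaces $(M,\varphi^{-1}(0),\varphi)$ indexed by $(c,y)$, and take the union of the resulting open sets.
\end{proof}

\end{document}
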